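\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{tikz-cd}
\usepackage{hyperref}
\usepackage[top=1in, left=1.5in, right=1.5in, bottom=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\mup}{\mathrm{mup}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\on}{\text{ on }}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sp}{Sp}
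\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Ext}{Ext}

\title{The May filtration on THH and chromatic convergence in algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of Waldhausen's chromatic convergence conjecture for $\MU$ and $\BP$: their algebraic $K$-theory is the limit of the $K$-theories of their chromatic localizations. By descent, we deduce that Waldhausen's map $K(\sphere_{(p)}) \to \varprojlim K(L_n\sphere)$ has a retraction. The proof uses the May filtration on topological Hochschild homology.
\end{abstract}

\tableofcontents

\section{Introduction}

Trace methods and descent give good control over the algebraic $K$-theory of a connective ring spectrum. The Dundas--Goodwillie--McCarthy theorem \cite{DGM} reduces it to $K(\pi_0)$ and topological cyclic homology ($\TC$). The latter satisfies flat descent in the commutative case, by a theorem of Keenan \cite{Keenan}, and $K$-theory itself satisfies descent along $\sphere \to \MU$, by a theorem of Dundas--Rognes \cite{DR}. All three results assume connectivity. Waldhausen's program \cite{Waldhausen} for studying $K(\sphere)$, on the other hand, passes through nonconnective rings. Fix a prime $p$ and consider the tower of chromatic localizations
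\[
K(\sphere_{(p)}) \longrightarrow \cdots \longrightarrow K(L_2\sphere) \longrightarrow K(L_1\sphere) \longrightarrow K(L_0\sphere) = K(\mathbb{Q}).
\]
Waldhausen conjectured that this tower converges to $K(\sphere_{(p)})$; see \cite{Waldhausen} and the discussions in \cite{BM} and \cite[\S 8]{Rognes}. McClure--Staffeldt \cite{MS} proved the version in which each $L_n\sphere$ is replaced by its connective cover. Since then, the tower has been shown to stabilize after each telescopic localization \cite{LMMT,CMNN}, and individual terms of this and similar towers have been described \cite{BM,BL,ABG,Levy}. We know of no earlier convergence theorem for the integral, nonconnective tower of any ring spectrum, apart from cases where the tower is eventually constant. Writing $\MU$ for $p$-local complex bordism, our main result is the following:

\begin{thm}\label{thm:main}
Let $p$ be any prime.
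\begin{enumerate}
\item Let $R$ be $\MU$, $\BP$, or $\MU^{\otimes k}$ for some $k \geq 1$. Then
\[
K(R) \longrightarrow \varprojlim_n K(L_nR)
\]
is an equivalence, and $K_i(R) \to \{K_i(L_nR)\}_n$ is a pro-isomorphism for every $i \in \zz$.
\item The composite
\[
K(\sphere_{(p)}) \longrightarrow \varprojlim_n K(L_n\sphere) \longrightarrow \varprojlim_n \Tot K(L_n\MU^{\otimes \bullet+1})
\]
is an equivalence. In particular, Waldhausen's map has a retraction as a map of commutative ring spectra. For each $i$, the map $K_i(\sphere_{(p)}) \to K_i(L_n\sphere)$ is split injective for all large $n$.
\end{enumerate}
\end{thm}

Part (1) holds for a larger class of $\MU$-algebras (Theorem \ref{thm:admissible}). Part (2) holds for a larger class of connective ring spectra, including some spherical group rings, and for the finite localizations $L_n^f$ as well (Theorem \ref{thm:descent}). For the sphere, we obtain only half of Waldhausen's conjecture: the tower detects all of $K(\sphere_{(p)})$, and it converges once descent along $\sphere \to \MU$ is imposed on each term. We do not decide whether the complementary summand of $\varprojlim K(L_n\sphere)$ vanishes.

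The argument of \cite{MS} rests on the fact that $K$-theory preserves highly connected maps of connective rings. It does not apply here. For example, the fiber of $\MU \to L_n\MU$ has homotopy in arbitrarily negative degrees for every $n \geq 1$. Our strategy is to adjoin an invertible class $u$ of degree two to $R$ and to take the connective cover $e$ of the result. This moves the classes $v_0, v_1, \ldots$ into degree zero. Chromatic localization is then induced by Zariski localization of the connective ring $e$, to which trace methods apply. The cost of inverting $u$ again is computed by d\'evissage, as in the work of Blumberg--Mandell \cite{BM} and Barwick--Lawson \cite{BL}; d\'evissage and trace methods are also combined in Levy's work on the $K(1)$-local sphere \cite{Levy}. What remains is to show that $\TC(e)$, with supports in the locus $v_0 = \cdots = v_{n-1} = 0$, vanishes in the limit. Following the method of \cite{Keenan}, we use the May filtration of Angelini-Knoll--Salch \cite{AKS} to reduce this to Eilenberg--Mac Lane spectra. There it follows from the vanishing of local cohomology below the depth.

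The paper is organized as follows. Section 2 collects the facts about $K$-theory with supports that we need. Section 3 proves the vanishing statements for a discrete polynomial ring. In Section 4, we introduce the class of admissible $\MU$-algebras and use the May filtration to prove the vanishing statement for $\TC$. In Section 5, we assemble these results and apply descent to reach the sphere.

We work in the language of \cite{HA}. Ring spectra and algebras are $\mathbb{E}_1$ unless they are called commutative, in which case they are $\mathbb{E}_\infty$. Modules are left modules. We write $K$ for nonconnective $K$-theory, a localizing invariant in the sense of \cite{BGT}; since our results are degreewise pro-statements, they also hold for connective $K$-theory. We write $\TT$ for the circle group and $\TC$ for integral topological cyclic homology. We put $v_0 = p$, and for $i \geq 1$ we let $v_i \in \pi_{2p^i-2}\MU$ be the coefficient of $x^{p^i}$ in the $p$-series. The classes $v_1, v_2, \ldots$ are part of a set of polynomial generators of $\pi_*\MU$ over $\zz_{(p)}$. The functor $L_n$ is localization at Johnson--Wilson theory $E(n)$, and is smashing \cite[7.5.6]{Ravenel}.

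\section{$K$-theory with supports}

The results of this section are variations on standard ones. We need the following:
\begin{enumerate}
\item the fiber of $K(R) \to K(L_nR)$, for an $\MU$-algebra $R$, is $K$-theory with supports;
\item adjoining an invertible class of even degree loses no information in $K$-theory;
\item a d\'evissage theorem for connective covers of periodic rings; and
\item a criterion for a tower to be pro-zero on homotopy groups.
\end{enumerate}

\subsection{Supports and localization}

\begin{defn}
Let $B$ be a commutative ring spectrum, let $x = (x_1, \ldots, x_r)$ be a sequence of elements of even degree in $\pi_*B$, and let $A$ be a $B$-algebra. We write $\Perf(A \on x)$ for the $\infty$-category of perfect $A$-modules $M$ with $M[x_i^{-1}] \simeq 0$ for all $i$, and $K(A \on x)$ for its $K$-theory. For $S \subseteq \{1, \ldots, r\}$, we put $x_S = \prod_{i \in S} x_i$.
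\end{defn}

\begin{lem}\label{lem:supports}
As a thick subcategory, $\Perf(A \on x)$ is generated by the Koszul object $A/x = A \otimes_B B/x_1 \otimes_B \cdots \otimes_B B/x_r$. For any further element $y$ of even degree, there is a natural fiber sequence
\[
K(A \on x, y) \longrightarrow K(A \on x) \longrightarrow K(A[y^{-1}] \on x).
\]
Consequently, $K(A \on x)$ is the total fiber of the cube $S \mapsto K(A[x_S^{-1}])$.
\end{lem}

\begin{proof}
Let $\mathcal{T}(A,x)$ be the $\infty$-category of all $A$-modules killed by inverting each $x_i$. If $M \in \mathcal{T}(A,x)$ is nonzero, then so is $M/x_1$, and by induction so is $M/x$. The latter is a shift of the mapping spectrum from $A/x$ to $M$. Thus $A/x$ is a compact generator of $\mathcal{T}(A,x)$, which gives the first claim. Inverting $y$ exhibits $\mathcal{T}(A[y^{-1}],x)$ as the quotient of $\mathcal{T}(A,x)$ by $\mathcal{T}(A,(x,y))$. By the Neeman--Thomason theorem \cite{Neeman}, the compact objects form an exact sequence, and we apply $K$. The last claim follows by induction on $r$.
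\end{proof}

\begin{lem}\label{lem:chromatic}
For an $\MU$-algebra $R$, there is a fiber sequence of towers
\[
K(R \on v_0, \ldots, v_n) \longrightarrow K(R) \longrightarrow K(L_nR).
\]
\end{lem}

\begin{proof}
For an $\MU$-module $M$, the fiber of $M \to L_nM$ is the tensor product over $\MU$ of $M$ with the modules $\fib(\MU \to \MU[v_i^{-1}])$, $0 \leq i \leq n$; see \cite[\S 6]{GM}. Hence the $L_n$-acyclic $R$-modules are those in $\mathcal{T}(R,(v_0, \ldots, v_n))$. As $L_n$ is smashing, the quotient is the $\infty$-category of $L_nR$-modules, and we conclude as before.
\end{proof}

\subsection{Laurent extensions}

Let $B$ be a commutative ring spectrum and let $d$ be an even integer. Let $B[z]$ be the free $B$-algebra on a class $z$ of degree $d$. Its homotopy ring is $(\pi_*B)[z]$, and we let $B[z^{\pm1}]$ be its localization at $z$. By a $B$-linear category, we mean a small idempotent complete stable $\infty$-category with an action of $\Perf(B)$. The next lemma is part of the fundamental theorem of Bass, with the usual proof.

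\begin{lem}\label{lem:laurent}
For a $B$-linear category $C$, the spectrum $K(C)$ is a retract of
\[
\Omega K\big(C \otimes_{\Perf(B)} \Perf(B[z^{\pm1}])\big),
\]
naturally in $C$.
\end{lem}

\begin{proof}
For a $B$-linear category $D$, let $F(D)$ be the functor $C \mapsto K(C \otimes_{\Perf(B)} D)$. Since $\Perf(B)$ is rigid, tensor products over it preserve exact sequences. Thus $F$ is a localizing invariant of $B$-linear categories, with values in a stable $\infty$-category of functors. It suffices to exhibit $F(\Perf(B))$ as a retract of $\Omega F(\Perf(B[z^{\pm1}]))$.

Let $N \subseteq \Perf(B[z])$ be the thick subcategory generated by the cofiber $B[z]/z$, and let $j$ be its inclusion. The quotient is $\Perf(B[z^{\pm1}])$, so we have a fiber sequence
\[
\Omega F(\Perf(B[z^{\pm1}])) \longrightarrow F(N) \xrightarrow{F(j)} F(\Perf(B[z])).
\]
The underlying $B$-module of $B[z]/z$ is $B$. Hence there are $B$-linear functors
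\[
s : \Perf(B) \to N, \quad M \mapsto B[z]/z \otimes_B M, \qquad\qquad r : N \to \Perf(B),
\]
with $r$ the forgetful functor, and $rs \simeq \mathrm{id}$. If $i : \Perf(B) \to \Perf(B[z])$ is extension of scalars, there is a cofiber sequence of functors $\Sigma^d i \to i \to js$. By additivity, $F(js) \simeq F(i) - (-1)^dF(i) \simeq 0$. So $F(s)$ lifts to $\Omega F(\Perf(B[z^{\pm1}]))$, and $F(r)$ provides a left inverse to the lift.
\end{proof}

\subsection{D\'evissage}

\begin{defn}
A ring is \emph{regular coherent} if it is left coherent and every finitely presented module has a finite resolution by finitely generated projective modules. A ring $Q$ is \emph{stably regular} if $Q[y_1, \ldots, y_a, z_1^{\pm1}, \ldots, z_b^{\pm1}]$ is regular coherent for all $a, b \geq 0$.
\end{defn}

\begin{exam}\label{exam:regular}
A left Noetherian ring of finite global dimension is stably regular. A filtered colimit of regular coherent rings along flat maps is regular coherent, because a finite presentation is defined at a finite stage and a resolution can be base changed from there. Therefore, if $Q$ is stably regular, so is a polynomial ring over $Q$ on any set of variables.
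\end{exam}

The following is a version with supports of the d\'evissage theorems of \cite{BM,BL}.

\begin{prop}\label{prop:devissage}
Let $B$ be a connective commutative ring spectrum, let $u \in \pi_2B$, and let $x$ be a finite sequence in $\pi_0B$. Let $e$ be a $B$-algebra with $\pi_*e = P[u]$, where $P = \pi_0e$ is stably regular. Then restriction along $e \to P$ induces an equivalence
\[
K(P \on x) \longrightarrow K(e \on u, x).
\]
\end{prop}

\begin{proof}
Let $\mathcal{D}$ be the $\infty$-category of $e$-modules with finitely many nonzero homotopy groups, each finitely presented over $P$. By coherence, $\mathcal{D}$ is a thick subcategory. It contains $e/u \simeq P$, so it contains $\Perf(e \on u)$. Conversely, a finitely presented $P$-module lies in the thick subcategory generated by $P$, by regularity. Using Postnikov towers, we find that $\mathcal{D} = \Perf(e \on u)$.

It follows that truncation defines a bounded $t$-structure on $\Perf(e \on u,x)$. Its heart consists of the finitely presented $P$-modules killed by inverting each $x_i$. In the same way, $\Perf(P \on x)$ has a bounded $t$-structure with this heart. The restriction functor is $t$-exact and is an equivalence on hearts. Barwick's theorem of the heart \cite[6.1]{Barwick} says that the connective $K$-theory of a stable $\infty$-category with a bounded $t$-structure is that of its heart. So our map is an isomorphism on $K_i$ for $i \geq 0$.

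Now let $b > 0$. By Lemma \ref{lem:laurent}, applied $b$ times over $\sphere$ with $d = 0$, our map on $K_{-b}$ is a retract of the corresponding map on $K_0$ for the $B$-algebra $e \otimes \sphere[\zz^b]$. This algebra again satisfies the hypotheses, so the map on $K_{-b}$ is an isomorphism.
\end{proof}

\subsection{Towers with countable homotopy}

\begin{lem}\label{lem:countable}
Let $\{X_n\}$ be a tower of spectra with countable homotopy groups. If $\varprojlim X_n \simeq 0$, then the tower $\{\pi_iX_n\}$ is pro-zero for every $i$.
\end{lem}

\begin{proof}
By the Milnor sequence, both $\varprojlim \pi_iX_n$ and $\varprojlim^1 \pi_iX_n$ vanish. A tower of countable groups with vanishing $\varprojlim^1$ is Mittag-Leffler \cite{Gray}. Its stable images form a tower of surjections with limit zero, so they are zero.
\end{proof}

\begin{rmk}\label{rmk:countable}
If a ring spectrum $A$ has countable homotopy groups, then so does $K(A)$. Indeed, $\Perf(A)$ has countably many equivalence classes of objects and its mapping spaces have countable homotopy groups, so the same is true at each level of the $S_\bullet$-construction. The negative $K$-groups are handled by Lemma \ref{lem:laurent}.
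\end{rmk}

\section{Convergence for Eilenberg--Mac Lane spectra}

In this section we treat discrete rings. Fix an integer $m \geq 1$, a ring $Q$, and central elements $w_0, \ldots, w_{m-1}$ of $Q$. Let
\[
P = Q[w_m, w_{m+1}, \ldots]
\]
be a polynomial ring. For a finite set $S \subseteq \nn$, we put $P_S = P[w_S^{-1}]$.

\begin{defn}
A \emph{diagram} in a stable $\infty$-category is a functor $S \mapsto X_S$ on the poset of finite subsets of $\nn$. We write $\Gamma_nX$ for the total fiber of its restriction to the subsets of $\{0, \ldots, n-1\}$. The projections $\Gamma_{n+1}X \to \Gamma_nX$ make these into a tower.
\end{defn}

By Lemma \ref{lem:supports}, the diagram $K(P_\bullet)$ has $\Gamma_nK(P_\bullet) \simeq K(P \on w_0, \ldots, w_{n-1})$. The maps in this tower are induced by inclusions of subcategories. The next argument is a simple form of the one used by Quillen to prove Gersten's conjecture \cite[\S 7.5]{Quillen}.

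\begin{prop}\label{prop:gersten}
For $n \geq m$, the map $\Gamma_{n+1}K(P_\bullet) \to \Gamma_nK(P_\bullet)$ is null. In particular, $\varprojlim_n \Gamma_nK(P_\bullet) \simeq 0$.
\end{prop}

\begin{proof}
Write $P = P'[w_n]$, where $P'$ is the polynomial ring over $Q$ on the other variables. Note that $P'$ contains $w_0, \ldots, w_{n-1}$. The underlying $P'$-module of the Koszul object $P/(w_0, \ldots, w_n)$ is $P'/(w_0, \ldots, w_{n-1})$. By Lemma \ref{lem:supports}, every object of $\Perf(P \on w_0, \ldots, w_n)$ is therefore perfect over $P'$. So $T(M) = P \otimes_{P'} M$ defines an exact functor
\[
T : \Perf(P \on w_0, \ldots, w_n) \longrightarrow \Perf(P \on w_0, \ldots, w_{n-1}).
\]
The exact sequence of bimodules
\[
0 \longrightarrow P \otimes_{P'} P \xrightarrow{\,w_n \otimes 1 - 1 \otimes w_n\,} P \otimes_{P'} P \longrightarrow P \longrightarrow 0
\]
exhibits the inclusion functor as the cofiber of a natural transformation $T \to T$. By additivity, the inclusion is null on $K$-theory.
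\end{proof}

We now turn to $\THH$. The following condition is what will be needed to pass to $\TC$.

\begin{defn}
A diagram $X$ of connective spectra with $\TT$-action is \emph{negligible} if
\[
\varprojlim_n \Gamma_nX \simeq 0 \qquad \text{and} \qquad \varprojlim_n\, (\Gamma_nX)_{hC_\ell} \simeq 0 \quad \text{for every prime } \ell.
\]
\end{defn}

\begin{lem}\label{lem:filtration}
Let $X$ be a diagram of connective spectra with $\TT$-action. Suppose that $X$ has a filtration $\cdots \to \Fil^1 \to \Fil^0 = X$ by such diagrams, in which every $\Fil^k_S$ is $k$-connective. If each $\gr^k = \Fil^k/\Fil^{k+1}$ is negligible, then so is $X$.
\end{lem}

\begin{proof}
Let $G$ be either the forgetful functor to spectra or $(-)_{hC_\ell}$. It is exact and preserves connectivity. The total fiber of an $n$-cube of $k$-connective spectra is $(k-n)$-connective, so $G(\Gamma_n\Fil^k)$ is $(k-n)$-connective. For fixed $n$, it follows that
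\[
G(\Gamma_nX) \simeq \varprojlim_k G\big(\Gamma_n(X/\Fil^k)\big).
\]
Commuting the limits over $n$ and $k$, it suffices to show that each $X/\Fil^k$ is negligible. This holds because it is a finite extension of the diagrams $\gr^0, \ldots, \gr^{k-1}$.
\end{proof}

\begin{prop}\label{prop:special}
Let $Y$ be a spectrum with free integral homology. Let $X$ be a diagram of connective spectra with $\TT$-action whose underlying diagram of spectra is $S \mapsto \THH(P_S) \otimes Y$. Then $X$ is negligible.
\end{prop}

\begin{proof}
We first compute the homotopy groups of $X$. For a finite set $S$, let $S' = S \cap \{0, \ldots, m-1\}$ and $Q_{S'} = Q[w_{S'}^{-1}]$. Let $\Pi_S$ be the free commutative monoid on $w_m, w_{m+1}, \ldots$, with the generators indexed by $S \setminus S'$ inverted. Then $P_S \simeq Q_{S'} \otimes \sphere[\Pi_S]$, and so
\[
X_S \simeq \THH(Q_{S'}) \otimes \THH(\sphere[\Pi_S]) \otimes Y,
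\]
naturally in $S$. The first factor is naturally a $\zz$-module spectrum, through the map $\zz \to \THH(\zz)$. The integral homology of the second factor is the Hochschild homology $\Omega^*_{\zz[\Pi_S]/\zz}$. This is free over $\zz[\Pi_S]$ on the exterior monomials in the $dw_i$, a basis which does not depend on $S$. By the K\"unneth formula, the diagram of abelian groups $M = \pi_jX$ is a direct sum of diagrams of the form
\begin{equation}\label{eq:form}
S \longmapsto N_{S'} \otimes_\zz \zz[\Pi_S],
\end{equation}
where $N$ is an $m$-cube of abelian groups.

Next, we form $\Gamma_nM$ in the derived category $D(\zz)$, for $n \geq m$. The fiber of $\zz[w] \to \zz[w^{\pm1}]$ is a free abelian group in cohomological degree $1$. Hence $\Gamma_n$ of the diagram \eqref{eq:form} is the tensor product of the total fiber of $N$ with a free abelian group in cohomological degree $n-m$. It follows that $\Gamma_nM$ has cohomology only in degrees $n-m, \ldots, n$. Objects of $D(\zz)$ are sums of their shifted cohomology groups, and $\Ext^s_\zz$ vanishes for $s \geq 2$. Therefore the map
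\[
\Gamma_{n+m+2}M \longrightarrow \Gamma_nM
\]
is null in $D(\zz)$.

Finally, consider the Whitehead filtration $\tau_{\geq \ast}X$. Since $B\TT$ is simply connected, the heart of the pointwise $t$-structure on spectra with $\TT$-action is the category of abelian groups. So the $j$-th graded piece is the image of $\Sigma^jM$ under the exact functor that regards an object of $D(\zz)$ as a spectrum with trivial action. By the previous paragraph, its tower $\{\Gamma_n\}$ is pro-zero as a tower of spectra with $\TT$-action, and it remains so after applying any exact functor. Thus each graded piece is negligible, and Lemma \ref{lem:filtration} applies.
\end{proof}

\section{The May filtration on $\THH$ with supports}

We now attach to a suitable $\MU$-algebra a connective ring spectrum whose $\pi_0$ is a ring $P$ as in Section 3. We then extend Proposition \ref{prop:special} to this ring spectrum.

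\subsection{Admissible algebras and their periodic covers}

\begin{defn}\label{defn:admissible}
An $\MU$-algebra $R$ is \emph{admissible} if its homotopy is concentrated in even degrees and, as an ungraded ring,
\[
\bigoplus_{k \in \zz} \pi_{2k}R = Q[v_m, v_{m+1}, \ldots]
\]
is a polynomial ring, for some $m \geq 1$ and some countable, stably regular subring $Q$ containing $v_0, \ldots, v_{m-1}$.
\end{defn}

\begin{exam}\label{exam:admissible}
By Example \ref{exam:regular}, the following are admissible, with $m = 1$.
\begin{enumerate}
\item The tensor powers $\MU^{\otimes k}$, $k \geq 1$, regarded as $\MU$-algebras through the first factor.
\item The spectrum $\BP$. It is an $\MU$-algebra through an $\mathbb{E}_2$ complex orientation \cite{CM}, and the images of $v_1, v_2, \ldots$ are polynomial generators of $\pi_*\BP$.
\item The algebra $\MU \otimes A$, whenever $\MU_*A$ is polynomial over $\MU_*$ on countably many generators of even degree. For instance, $A$ may be $\mathrm{MSU}$, $\mathrm{MSp}$, Ravenel's $X(k)$, or $\sphere[\Omega S^{2k+1}]$ for $k \geq 1$.
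\item The group ring $\MU[G]$ of a torsion-free polycyclic group $G$, since $\zz_{(p)}[G]$ is Noetherian of finite global dimension.
\end{enumerate}
\end{exam}

Let $\MUP$ be the $p$-local Thom spectrum over $\zz \times BU$. It is a commutative $\MU$-algebra with $\pi_*\MUP = (\pi_*\MU)[u^{\pm1}]$, where $|u| = 2$. Let $\mup = \tau_{\geq 0}\MUP$, and put
\[
w_i = v_iu^{1-p^i} \in \pi_0\mup.
\]

\begin{defn}\label{defn:cover}
Let $R$ be an admissible $\MU$-algebra. Its \emph{periodization} is $E = R \otimes_{\MU} \MUP$, and its \emph{periodic cover} is the $\mup$-algebra $e = \tau_{\geq 0}E$. We put $P = \pi_0e$, and $e_S = e[w_S^{-1}]$ for a finite set $S \subseteq \nn$.
\end{defn}

The map sending $a \in \pi_{2k}R$ to $au^{-k}$ identifies the ring in Definition \ref{defn:admissible} with $P$, and takes $v_i$ to $w_i$. Thus $P = Q[w_m, w_{m+1}, \ldots]$ is as in Section 3, and it is stably regular. We have
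\[
\pi_*e = P[u], \qquad e[u^{-1}] \simeq E, \qquad \pi_*e_S = P_S[u].
\]
Since the $w_i$ have degree zero, every $e_S$ is connective.

\subsection{The May filtration on $\THH(e_S)$}

For a connective ring spectrum $A$, let $\gr A$ be the associated graded of its Whitehead tower. This is an algebra in graded spectra, with $\Sigma^kH\pi_kA$ in weight $k$. The May filtration is the cyclic bar construction of the Whitehead tower. We recall its properties.

\begin{thm}[{\cite[3.3.10, 3.5.4]{AKS}, \cite[\S 4.2]{Keenan}}]\label{thm:may}
For a connective ring spectrum $A$, there is a natural filtration of $\THH(A) = \Fil^0$ by spectra with $\TT$-action, such that $\Fil^k$ is $k$-connective and $\gr^k$ is the weight $k$ part of $\THH(\gr A)$.
\end{thm}

\begin{prop}\label{prop:negligible}
Let $e$ be the periodic cover of an admissible $\MU$-algebra. The diagrams $\THH(e_\bullet)$ and $\THH(P_\bullet)$ are negligible.
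\end{prop}

\begin{proof}
The second claim is Proposition \ref{prop:special} with $Y = \sphere$.

For the first, give nonnegatively graded spectra the $t$-structure in which an object is connective if its weight $k$ part is $k$-connective for all $k$. This $t$-structure is compatible with the tensor product, and algebras lying in its heart form the ordinary category of graded rings. Let $\sphere[u]$ be the free algebra on $S^2$, placed in weight $2$. Both $\gr e_S$ and $P_S \otimes \sphere[u]$ lie in the heart, and both have homotopy ring $P_S[u]$. They are therefore equivalent, naturally in $S$.

By Theorem \ref{thm:may}, the $k$-th graded piece of the May filtration on $\THH(e_S)$ is then
\[
\THH(P_S) \otimes Y_k,
\]
where $Y_k$ is the weight $k$ part of $\THH(\sphere[u])$. The integral homology of $\THH(\sphere[u])$ is $\zz[u] \otimes \Lambda(du)$, so each $Y_k$ has free homology. By Proposition \ref{prop:special}, every graded piece is negligible. We conclude by Lemma \ref{lem:filtration}.
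\end{proof}

\subsection{Topological cyclic homology}

For a connective ring spectrum $A$, Nikolaus--Scholze \cite[1.5]{NS} give a natural fiber sequence
\begin{equation}\label{eq:NS}
\TC(A) \longrightarrow \THH(A)^{h\TT} \longrightarrow \prod_{\ell \text{ prime}} \big(\THH(A)^{tC_\ell}\big)^{h\TT}.
\end{equation}

\begin{cor}\label{cor:TC}
Let $e$ be the periodic cover of an admissible $\MU$-algebra. Then
\[
\varprojlim_n \Gamma_n\TC(e_\bullet) \simeq 0 \qquad \text{and} \qquad \varprojlim_n \Gamma_n\TC(P_\bullet) \simeq 0.
\]
\end{cor}

\begin{proof}
Let $X$ be $\THH(e_\bullet)$ or $\THH(P_\bullet)$. Being a finite limit, $\Gamma_n$ commutes with all the functors in \eqref{eq:NS}. The limit over $n$ commutes with homotopy fixed points and with products. So it suffices to show that $\varprojlim \Gamma_nX$ and $\varprojlim (\Gamma_nX)^{tC_\ell}$ vanish. The first vanishes by Proposition \ref{prop:negligible}. For the second, we have a cofiber sequence
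\[
\varprojlim_n\, (\Gamma_nX)_{hC_\ell} \longrightarrow \Big(\varprojlim_n \Gamma_nX\Big)^{hC_\ell} \longrightarrow \varprojlim_n\, (\Gamma_nX)^{tC_\ell},
\]
whose first two terms vanish by the same proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first prove convergence for admissible algebras, by passing from $P$ to $e$, from $e$ to $E$, and from $E$ to $R$. We then descend to the sphere. Throughout, $w_{<n}$ denotes the sequence $(w_0, \ldots, w_{n-1})$, and similarly for $v_{<n}$.

\begin{prop}\label{prop:cover}
Let $e$ be the periodic cover of an admissible $\MU$-algebra. Then $\varprojlim_n K(e \on w_{<n}) \simeq 0$.
\end{prop}

\begin{proof}
Each $e_S \to P_S$ is a map of connective ring spectra that is an isomorphism on $\pi_0$. By the Dundas--Goodwillie--McCarthy theorem \cite[7.0.0.2]{DGM}, the square
\begin{center}
\begin{tikzcd}
K(e_S) \arrow[r] \arrow[d] & \TC(e_S) \arrow[d] \\
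K(P_S) \arrow[r] & \TC(P_S)
\end{tikzcd}
\end{center}
is cartesian. (The theorem is stated for connective $K$-theory. This makes no difference, as the groups $K_i$, $i \leq 0$, of a connective ring spectrum depend only on $\pi_0$ \cite[9.53]{BGT}.) The square remains cartesian after applying $\varprojlim_n \Gamma_n$. The lower left corner then vanishes by Proposition \ref{prop:gersten}, and the right column vanishes by Corollary \ref{cor:TC}. So the upper left corner vanishes, and by Lemma \ref{lem:supports} it is $\varprojlim_n K(e \on w_{<n})$.
\end{proof}

\begin{thm}\label{thm:admissible}
Let $R$ be an admissible $\MU$-algebra. Then $K(R) \to \varprojlim_n K(L_nR)$ is an equivalence, and $K_i(R) \to \{K_i(L_nR)\}_n$ is a pro-isomorphism for every $i \in \zz$.
\end{thm}

\begin{proof}
Let $E$, $e$ and $P$ be as in Definition \ref{defn:cover}. Lemma \ref{lem:supports} and Proposition \ref{prop:devissage} give a fiber sequence of towers
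\[
K(P \on w_{<n}) \longrightarrow K(e \on w_{<n}) \longrightarrow K(E \on w_{<n}).
\]
The first two have limit zero, by Propositions \ref{prop:gersten} and \ref{prop:cover}, and hence so does the third. As $u$ is a unit in $\pi_*E$, we have $\Perf(E \on w_{<n}) = \Perf(E \on v_{<n})$.

The class $u$ identifies $\MUP$, as an $\MU$-algebra, with $\MU[z^{\pm1}]$ for $|z| = 2$. Comparing Koszul generators, we see that
\[
\Perf(R \on v_{<n}) \otimes_{\Perf(\MU)} \Perf(\MUP) \simeq \Perf(E \on v_{<n}).
\]
By Lemma \ref{lem:laurent}, the tower $\{K(R \on v_{<n})\}$ is a retract of the tower $\{\Omega K(E \on v_{<n})\}$. Its limit therefore vanishes, and Lemma \ref{lem:chromatic} gives the first claim.

The rings $R[v_S^{-1}]$ have countable homotopy groups. By Lemma \ref{lem:supports} and Remark \ref{rmk:countable}, so do the spectra $K(R \on v_{<n})$. The second claim now follows from Lemma \ref{lem:countable}.
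\end{proof}

Together with Example \ref{exam:admissible}, this proves part (1) of Theorem \ref{thm:main}.

\begin{rmk}
Some hypothesis on the classes $v_i$ for large $i$ is needed. For $R = \BP\langle k\rangle$ and $n \geq k$, the fiber of $K(R) \to K(L_nR)$ is $K(\mathbb{F}_p)$, by d\'evissage; compare \cite{BL,ABG}.
\end{rmk}

To pass to the sphere, we use the following case of the descent theorem of Dundas--Rognes. As above, it makes no difference whether connective or nonconnective $K$-theory is used.

\begin{thm}[{\cite[Theorem 1.2 and its proof]{DR}}]\label{thm:DR}
Let $A$ be a connective $p$-local ring spectrum, and put $A^\bullet = \MU^{\otimes \bullet+1} \otimes A$. The connectivity of the map $K(A) \to \Tot_j K(A^\bullet)$ tends to infinity with $j$. In particular, $K(A) \simeq \Tot K(A^\bullet)$.
\end{thm}

\begin{thm}\label{thm:descent}
Let $A$ be a connective $p$-local ring spectrum such that $\MU \otimes A$ is admissible. Then the composite
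\[
K(A) \longrightarrow \varprojlim_n K(L_n^fA) \longrightarrow \varprojlim_n K(L_nA) \longrightarrow \varprojlim_n \Tot K(L_nA^\bullet)
\]
is an equivalence. If $A$ is commutative, these are maps of commutative ring spectra. For each $i$ and all large $n$, the maps $K_i(A) \to K_i(L_n^fA)$ and $K_i(A) \to K_i(L_nA)$ are split injective.
\end{thm}

\begin{proof}
Regard $A^k$ as an $\MU$-algebra through its first factor. Then $A^k \simeq \MU^{\otimes k+1} \otimes_{\MU} A^0$, so $\pi_*A^k$ is a polynomial ring over $\pi_*A^0$ on countably many central variables of even degree. By Example \ref{exam:regular}, each $A^k$ is admissible. The cosimplicial structure maps need not be $\MU$-linear, but $L_n$ is a functor on all ring spectra. By Theorems \ref{thm:DR} and \ref{thm:admissible}, we obtain equivalences
\[
K(A) \simeq \Tot K(A^\bullet) \simeq \Tot \varprojlim_n K(L_nA^\bullet) \simeq \varprojlim_n \Tot K(L_nA^\bullet),
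\]
whose composite is the map in the statement. The claim about commutative rings holds because $K$, $L_n^f$ and $L_n$ are lax symmetric monoidal.

For the last claim, fix $i$. By Theorem \ref{thm:DR}, we may choose $j$ with $K_i(A) \cong \pi_i\Tot_jK(A^\bullet)$. The functor $\Tot_j$ is a finite limit, so the degreewise pro-isomorphisms of Theorem \ref{thm:admissible} show that
\[
K_i(A) \longrightarrow \{\pi_i\Tot_jK(L_nA^\bullet)\}_n
\]
is a pro-isomorphism. Its source is constant, so for all large $n$ the map $K_i(A) \to \pi_i\Tot_jK(L_nA^\bullet)$ has a left inverse. This map factors through $K_i(L_n^fA)$ and $K_i(L_nA)$.
\end{proof}

Taking $A = \sphere_{(p)}$ proves part (2) of Theorem \ref{thm:main}. By Example \ref{exam:admissible}, the theorem also applies to $\sphere_{(p)}[\Omega X]$ when $X$ is an odd-dimensional sphere or the classifying space of a torsion-free polycyclic group.

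The fiber of $K(\sphere_{(p)}) \to K(L_{n-1}^f\sphere)$ is the $K$-theory of the $\infty$-category $\Sp^\omega_{\geq n}$ of finite $p$-local spectra of type at least $n$. This gives a statement in the style of Gersten's conjecture, in which the type plays the role of codimension.

\begin{cor}
For each $i$, the map $K_i(\Sp^\omega_{\geq n}) \to K_i(\sphere_{(p)})$ is zero for all large $n$.
\end{cor}

\begin{proof}
Its image is the kernel of $K_i(\sphere_{(p)}) \to K_i(L_{n-1}^f\sphere)$, which is zero for large $n$ by Theorem \ref{thm:descent}.
\end{proof}

Finally, we record what remains of Waldhausen's conjecture. Let $D_n$ be the fiber of the descent map $K(L_n\sphere) \to \Tot K(L_n\MU^{\otimes \bullet+1})$.

\begin{cor}
There is a splitting
\[
\varprojlim_n K(L_n\sphere) \simeq K(\sphere_{(p)}) \oplus \varprojlim_n D_n.
\]
In particular, Waldhausen's conjecture holds if and only if $\varprojlim_n D_n \simeq 0$.
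\end{cor}

\begin{proof}
The spectrum $\varprojlim_n D_n$ is the fiber of the retraction provided by Theorem \ref{thm:descent}.
\end{proof}

\end{document}
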